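\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{obs}{Observation}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\ncsp}{\ensuremath{\mathsf{\#CSP}}}
\newcommand{\bis}{\ensuremath{\mathsf{\#BIS}}}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ZB}{Z_{\mathrm{B}}}

\title{The locality of log-supermodular weighted \ncsp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for any weighted \ncsp\ with positive log-supermodular weights, the logarithm of the partition function is a sum of terms which each depend only on the radius-$R$ neighbourhood of one variable, up to an error of $O(1/R)$ per unit of instance size. This holds at all temperatures and fields, on all instances, and the rate is optimal. Hence the free energy converges along every Benjamini--Schramm convergent sequence, and can be estimated in constant time at bounded degree. The same conclusions hold for independent sets in bipartite graphs and for the ferromagnetic Potts and random-cluster models. We deduce that the Bethe approximation to these spin models is asymptotically exact on all locally tree-like graphs. When arbitrary positive unary weights are allowed, we obtain a dichotomy: the free energy is either local or \NP-hard to approximate.
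\end{abstract}

\section{Introduction}\label{sec:intro}

The exact complexity of weighted counting constraint satisfaction is now understood. Bulatov~\cite{Bul} and Dyer and Richerby~\cite{DR} proved a dichotomy for unweighted problems. Bulatov, Dyer, Goldberg, Jalsenius, Jerrum and Richerby~\cite{BDGJJR} transferred it to nonnegative rational weights, and Cai and Chen~\cite{CC} extended it to complex weights. The reductions of~\cite{BDGJJR} also preserve approximation, but there the classification is far from complete. Even with free unary weights, it stops at the \emph{log-supermodular}, or ferromagnetic, problems~\cite{BDGJM,CDG}. These include \bis, the problem of counting independent sets in a bipartite graph~\cite{DGGJ}, and the random-cluster form of the ferromagnetic Potts model~\cite{GJ}.

The same problems have left a more basic question open. Suppose two large instances have nearly the same distribution of neighbourhoods of each fixed radius. Must they have nearly the same \emph{free energy} $n^{-1}\log Z$? Borgs, Chayes, Kahn and Lov\'asz~\cite{BCKL} showed that they must at high temperature, and Elek~\cite{Elek} treated graphs of subexponential growth. In general they need not, since neighbourhoods do not reveal whether a graph is bipartite. For ferromagnets, most work has concerned locally tree-like graphs, where the Bethe approximation predicts the answer. The prediction was proved for the Ising model in a uniform field by Dembo and Montanari~\cite{DM}, and for two-spin systems on regular bipartite graphs by Sly and Sun~\cite{SS}. For the Potts model it was proved at weak or strong interaction by Dembo, Montanari and Sun~\cite{DMS}, and on regular graphs in~\cite{DMSS,BBC}. Ruozzi~\cite{Ruo} showed that the Bethe value is always a lower bound for Boolean log-supermodular models. First-order phase transitions obstruct the usual arguments: a ferromagnet may have many locally stable phases, and one must decide which of them dominates.

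Here we answer the question for all positive log-supermodular weights. We construct functions $\Lambda_R$ of rooted neighbourhoods $B_R(v)$ of radius $R$ such that, for every instance $I$,
\[
 0\ \leq\ \log Z(I)-\sum_{v}\Lambda_R\big(B_R(v)\big)\ \leq\ C\,|I|/R\,.
\]
The constant $C$ depends only on the domain size and the weights. Nothing is assumed about correlation decay, degrees, girth or expansion. Among positive weights with free unary functions, we show that log-supermodularity is also necessary for locality.

The closest recent work is algorithmic. Liu and Yin~\cite{LY} approximate \bis\ in time $\exp(\widetilde O(n^{1/3}))$, and Narang~\cite{Nar} gives algorithms for \bis-hard problems on graphs of low threshold rank or high girth. We do not improve those running times, and we do not obtain an FPRAS for \bis. Our results concern additive approximation of $\log Z$, and the information needed to achieve it.

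The proof combines three known devices. The first writes $\log Z$ as the value of a sequential decision problem with Gumbel noise~\cite{Rust,HMJ}. The second is the Lov\'asz extension~\cite{Lov}, which makes that problem concave. The third is the extragradient method~\cite{Kor,Nem}, each step of which turns out to be local. Concavity is what selects the correct phase. Random orderings have been used before to localise entropy under spatial mixing~\cite{AP}, and local solution of a linear relaxation underlies Yoshida's theorem~\cite{Yos} on optimisation, the zero-temperature analogue of our problem.

Sections~\ref{sec:csp} and~\ref{sec:local} contain the definitions. Section~\ref{sec:concave} expresses $\log Z$ as a concave programme. Section~\ref{sec:main} proves the main theorem, shows that its rate is optimal, and deduces convergence of the Gibbs measures. Section~\ref{sec:dichotomy} gives the dichotomy. Section~\ref{sec:models} treats independent sets and the Potts model, and Section~\ref{sec:bethe} the Bethe approximation.

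\subsection{Weighted constraint satisfaction}\label{sec:csp}

Let $D=\{0,1,\ldots,q-1\}$ with $q\geq2$, and let $\F$ be a finite set of functions $f\colon D^r\to\R_{>0}$ of various arities $r\geq1$. An instance $I$ of $\ncsp(\F)$ has a set $V$ of $n$ variables and a list of constraints $\kappa=\langle\bv_\kappa,f_\kappa\rangle$. Here $f_\kappa\in\F$ has arity $r_\kappa$, and the scope $\bv_\kappa$ is an $r_\kappa$-tuple of variables. Constraints may be repeated. The \emph{degree} $d_v$ is the number of occurrences of $v$ in scopes, and the \emph{size} of $I$ is $|I|=\sum_v(1+d_v)$. Put $\varphi_\kappa=\log f_\kappa$ and, for $\sigma\in D^V$,
\[
 \varphi(\sigma)=\sum_\kappa\varphi_\kappa\big(\sigma(\bv_\kappa)\big),\qquad
 Z(I)=\sum_\sigma e^{\varphi(\sigma)},\qquad \mu(\sigma)=e^{\varphi(\sigma)}/Z(I)\,.
\]
We call $\mu$ the \emph{Gibbs measure}.

A function $\psi\colon D^r\to\R$ is \emph{supermodular} if $\psi(\mathbf a\vee\mathbf b)+\psi(\mathbf a\wedge\mathbf b)\geq\psi(\mathbf a)+\psi(\mathbf b)$, where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum. An \emph{increment} of $\psi$ is its change when one coordinate is raised from $a-1$ to $a$. Supermodularity holds exactly when every increment is a nondecreasing function of the other coordinates~\cite{Top}. We call $f$ \emph{log-supermodular} if $\log f$ is supermodular. Every positive unary function is log-supermodular, so external fields of either sign are included.

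\subsection{Local approximation}\label{sec:local}

Two variables are adjacent if they share a scope. The \emph{ball} $B_R(v)$ is the instance, rooted at $v$, formed by the variables within distance $R$ of $v$ and the constraints whose scopes lie among them. Balls are considered up to isomorphism. For a model defined on a graph, we use ordinary balls and degrees.

A sequence of instances \emph{converges locally}, in the sense of Benjamini and Schramm~\cite{BS}, if, for a uniformly random variable $v$, the distribution of $B_R(v)$ converges in total variation for every $R$. We also require $d_v$ to be uniformly integrable, which is automatic if the degrees are bounded.

\begin{defn}\label{def:local}
A family of instances is \emph{local} if, for every $\epsilon>0$, there are constants $R\geq1$ and $C'$, and a real function $\Lambda$ on balls, such that every instance $I$ in the family satisfies $|\Lambda(B_R(v))|\leq C'(1+d_v)$ for all $v$, and
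\[
 \Big|\log Z(I)-\sum_{v\in V}\Lambda\big(B_R(v)\big)\Big|\ \leq\ \epsilon\,|I|\,.
\]
\end{defn}

\begin{obs}\label{obs:local}
In a local family, $n^{-1}\log Z$ converges along every locally convergent sequence, and the limit depends only on the limiting distributions of balls. For fixed $\epsilon$ and bounded degree, $n^{-1}\log Z$ can be estimated to within $\epsilon$ by a randomised algorithm which inspects a constant number of variables, and by a deterministic algorithm in linear time.
\end{obs}

Indeed, uniform integrability bounds $|I|/n$ and makes the average of $\Lambda$ converge. At bounded degree there are finitely many balls of radius $R$. We may therefore tabulate rational approximations to $\Lambda$, and average them over a random sample of variables or over all variables.

\section{Reduction to a concave programme}\label{sec:concave}

In this section $\varphi$ may be any function on $D^V$, and $Z=\sum_\sigma e^{\varphi(\sigma)}$.

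Give each variable $v$ a \emph{label}, consisting of a \emph{time} $t_v$, uniform in $[0,1]$, and Gumbel variables $\gamma_{v,a}$ $(a\in D)$ of unit scale and mean zero. All of these are independent. We use the standard identity
\begin{equation}\label{eq:gumbel}
 \E\max_{a\in D}(s_a+\gamma_{v,a})\ =\ \log\sum_{a\in D}e^{s_a}\,.
\end{equation}
Let $\mathcal A_v$ be the $\sigma$-algebra generated by all the times and by the $\gamma_{u,a}$ with $t_u\leq t_v$. A random family $(x_v)_{v\in V}$ is \emph{adapted} if each $x_v$ is $\mathcal A_v$-measurable. A \emph{policy} is an adapted configuration $\sigma$.

\begin{lem}\label{lem:policy}
Let $\varphi\colon D^V\to\R\cup\{-\infty\}$, with $Z>0$. Then
\[
 \log Z\ =\ \max_{\text{policies }\sigma}\ \E\Big[\varphi(\sigma)+\sum_v\gamma_{v,\sigma_v}\Big]\,.
\]
\end{lem}
\begin{proof}
Condition on the times, and number the variables $1,\ldots,n$ in order of time. Let
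\[
 \varphi_i(a_1,\ldots,a_i)=\log\sum_{a_{i+1},\ldots,a_n}e^{\varphi(a_1,\ldots,a_n)},
\]
so $\varphi_0=\log Z$ and $\varphi_n=\varphi$. The $\gamma_{i,a}$ are independent of $\sigma_1,\ldots,\sigma_{i-1}$. Thus \eqref{eq:gumbel} gives
\[
 \E\big[\varphi_i(\sigma_1,\ldots,\sigma_i)+\gamma_{i,\sigma_i}\big]\ \leq\ \E\,\varphi_{i-1}(\sigma_1,\ldots,\sigma_{i-1})\,,
\]
with equality if $\sigma_i$ is chosen to maximise the expression in brackets. That choice is adapted. Combining these inequalities for $i=1,\ldots,n$ proves the lemma.
\end{proof}

Next we allow fractional values. Let
\[
 P=\{x\in\R^{q-1}:1\geq x_1\geq\cdots\geq x_{q-1}\geq0\}.
\]
For $x\in P$ and $\theta\in[0,1)$, let $[x]_\theta\in D$ be the number of indices $a$ with $x_a>\theta$. We apply this rounding to tuples coordinatewise, with the same $\theta$. The \emph{Lov\'asz extension} of $\psi\colon D^r\to\R$ is
\[
 \widehat\psi(x)=\int_0^1\psi([x]_\theta)\,d\theta\qquad(x\in P^r)\,.
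\]
A maximal chain in $D^r$ leads from $\mathbf 0$ to $(q-1,\ldots,q-1)$ by raising one coordinate by one at each step. Its \emph{increment vector} $y$ has as entry $y_{i,a}$ the increment of $\psi$ at the step which raises coordinate $i$ to $a$. Let $Y(\psi)$ be the convex hull of these vectors. The following fact is classical~\cite{Lov}.

\begin{lem}\label{lem:lovasz}
If $\psi$ is supermodular, then $\widehat\psi(x)=\psi(\mathbf 0)+\min_{y\in Y(\psi)}\ip yx$. The minimum is attained by any maximal chain containing all the points $[x]_\theta$.
\end{lem}
\begin{proof}
Fix a maximal chain, with increment vector $y$, and let $\tau\in D^r$. We can reach $\tau$ from $\mathbf0$ by taking the steps $(i,a)$ with $a\leq\tau_i$, in the order in which the chain takes them. At each step the other coordinates are no larger than they are on the chain. Hence
\[
 \psi(\tau)\leq\psi(\mathbf0)+\sum_i\sum_{a\leq\tau_i}y_{i,a},
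\]
with equality if $\tau$ is on the chain. Put $\tau=[x]_\theta$ and integrate over $\theta$. The points $[x]_\theta$ are totally ordered, so some maximal chain contains them all.
\end{proof}

Let $\mathcal X$ be the convex set of adapted families with values in $P$. Put $c_{v,a}=\gamma_{v,a}-\gamma_{v,a-1}$ for $1\leq a\leq q-1$ and, for finite-valued $\varphi$, define
\[
 J(x)=\E\big[\widehat\varphi(x)+\ip cx\big]\qquad(x\in\mathcal X)\,.
\]
If $\varphi$ is supermodular, then $J$ is concave by Lemma~\ref{lem:lovasz}. We write $\mathrm{KL}$ for relative entropy.

\begin{lem}\label{lem:relax}
We have $\max_{x\in\mathcal X}J(x)=\log Z$. If $x\in\mathcal X$, and $\nu$ is the distribution of $[x]_\theta$ for an independent uniform $\theta$, then $\mathrm{KL}(\nu\,\|\,\mu)\leq\log Z-J(x)$.
\end{lem}
\begin{proof}
For each $\theta$, the rounding $\sigma=[x]_\theta$ is a policy. Let $J_\theta$ be its value in Lemma~\ref{lem:policy}. Since $\E\gamma_{v,0}=0$, we have $J(x)=\int_0^1J_\theta\,d\theta\leq\log Z$. Every policy arises from a $\{0,1\}$-valued $x$, so the bound is attained.

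Let $\nu_\theta$ be the distribution of $\sigma$. Lemma~\ref{lem:policy}, applied to $\log\nu_\theta$ in place of $\varphi$, gives $\E\log\nu_\theta(\sigma)\leq-\E\sum_v\gamma_{v,\sigma_v}$. Therefore
\[
 \mathrm{KL}(\nu_\theta\,\|\,\mu)=\E\big[\log\nu_\theta(\sigma)-\varphi(\sigma)\big]+\log Z\ \leq\ \log Z-J_\theta\,.
\]
Now integrate over $\theta$ and use the convexity of relative entropy.
\end{proof}

For a square-integrable family $g=(g_v)$, put $(\Pi g)_v=\E[g_v\mid\mathcal A_v]$. This is the orthogonal projection onto the adapted families. It preserves locality, in the following sense.

\begin{obs}\label{obs:pi}
If $g_v$ is a function of the labels in a set $S\ni v$, then so is $(\Pi g)_v$. It is obtained by integrating out the $\gamma_{u,a}$ with $u\in S$ and $t_u>t_v$.
\end{obs}

\section{Locality of log-supermodular \ncsp}\label{sec:main}

\begin{thm}\label{thm:main}
Let every $f\in\F$ be log-supermodular, and let $b$ bound the absolute values of the increments of the functions $\log f$. Put $C=2(q-1)(1+4b^2)$. For each $R\geq2$ there is a function $\Lambda_R$ on balls such that, for every instance $I$ of $\ncsp(\F)$,
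\begin{equation}\label{eq:main}
 0\ \leq\ \log Z(I)-\sum_{v\in V}\Lambda_R\big(B_R(v)\big)\ \leq\ C\,|I|/R\,.
\end{equation}
Moreover $|\Lambda_R(B_R(v))|\leq C'(1+d_v)$, where $C'$ depends only on $\F$. In particular, the instances of $\ncsp(\F)$ form a local family.
\end{thm}
\begin{proof}
We first write the maximisation of $J$ as a bilinear game. Let $\mathcal Y$ be the set of random families $y=(y_\kappa)$ with $y_\kappa\in Y(\varphi_\kappa)$. These need not be adapted. Let $A$ be the linear map which copies $x_v$ to each occurrence of $v$ in a scope, and define
\[
 L(x,y)=\sum_\kappa\varphi_\kappa(\mathbf0)+\E\big[\ip y{Ax}+\ip cx\big]\,.
\]
By Lemma~\ref{lem:lovasz}, $J(x)=\min_{y\in\mathcal Y}L(x,y)$.

Consider the Hilbert space of pairs $z=(x,y)$, with $x$ adapted, and with norm
\[
 \|z\|^2=\sum_v(1+d_v)\,\E|x_v|^2+\sum_\kappa\E|y_\kappa|^2\,.
\]
The set $\mathcal Z=\mathcal X\times\mathcal Y$ is closed and convex, and its squared diameter is at most $(q-1)(1+4b^2)|I|$. The nearest-point projection $p$ onto $\mathcal Z$ acts separately at each outcome of the labels. It projects each $x_v$ onto $P$ and each $y_\kappa$ onto $Y(\varphi_\kappa)$. Define $T(z)=(x^\circ,y^\circ)$ by
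\[
 x^\circ_v=-\frac{\big(\Pi(A^{\mathsf T}y+c)\big)_v}{1+d_v}\,,\qquad y^\circ=Ax\,.
\]
Each $(A^{\mathsf T}y)_v$ is a sum of $d_v$ terms, and $\Pi$ is a contraction. So, by the Cauchy--Schwarz inequality, $T$ is $1$-Lipschitz. Also, for $z=(x,y)$ and $z'=(x',y')$,
\begin{equation}\label{eq:gap}
 \ip{T(z)}{z-z'}=L(x',y)-L(x,y')\,,
\end{equation}
since $x-x'$ is adapted.

Start from $z_0$, in which $x=0$ and each $y_\kappa$ is a fixed point of $Y(\varphi_\kappa)$ depending only on $f_\kappa$. For $0\leq k<K=\lfloor R/2\rfloor$, take the two \emph{half-steps}
\[
 w_k=p\big(z_k-T(z_k)\big),\qquad z_{k+1}=p\big(z_k-T(w_k)\big)\,.
\]
For any $z'\in\mathcal Z$, the defining property of $p$ and the Lipschitz bound give
\begin{align*}
 \ip{T(w_k)}{z_{k+1}-z'}&\leq\tfrac12\big(\|z_k-z'\|^2-\|z_k-z_{k+1}\|^2-\|z_{k+1}-z'\|^2\big),\\
 \ip{T(z_k)}{w_k-z_{k+1}}&\leq\tfrac12\big(\|z_k-z_{k+1}\|^2-\|z_k-w_k\|^2-\|w_k-z_{k+1}\|^2\big),\\
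 \ip{T(w_k)-T(z_k)}{w_k-z_{k+1}}&\leq\tfrac12\big(\|z_k-w_k\|^2+\|w_k-z_{k+1}\|^2\big).
\end{align*}
Their sum is
\[
 \ip{T(w_k)}{w_k-z'}\leq\tfrac12\big(\|z_k-z'\|^2-\|z_{k+1}-z'\|^2\big).
\]
Let $(\bar x,\bar y)$ be the average of $w_0,\ldots,w_{K-1}$. Summing over $k$ and using \eqref{eq:gap}, we obtain
\[
 L(x',\bar y)-L(\bar x,y')\ \leq\ \frac{(q-1)(1+4b^2)|I|}{2K}\ \leq\ \frac{C|I|}R\,.
\]
Choose $x'$ to maximise $J$, so that $L(x',\bar y)\geq\log Z$ by Lemma~\ref{lem:relax}. Choose $y'$ so that $L(\bar x,y')=J(\bar x)$. Then
\begin{equation}\label{eq:value}
 0\ \leq\ \log Z-J(\bar x)\ \leq\ C|I|/R\,.
\end{equation}

It remains to show that $J(\bar x)$ is a sum of local terms. We claim that, after $j$ half-steps, $x_v$ is a function of the labelled ball $B_j(v)$, and $y_\kappa$ is a function of $\kappa$ and the labelled balls $B_j(u)$ with $u$ in its scope. This is true for $j=0$. A half-step updates $y_\kappa$ using only the $x_u$ in its scope. It updates $x_v$ using only $d_v$, $c_v$, the $y_\kappa$ whose scopes contain $v$, and the operator $\Pi$. So the claim follows by induction from Observation~\ref{obs:pi}.

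Thus $\bar x_v$ is a function of the labelled ball $B_{2K-1}(v)$. Assign each constraint to the first variable in its scope, and put
\[
 \Lambda_R\big(B_R(v)\big)=\E\Big[\ip{c_v}{\bar x_v}+\sum_{\kappa\text{ assigned to }v}\widehat\varphi_\kappa\big(\bar x(\bv_\kappa)\big)\Big]\,.
\]
The right side depends only on $B_{2K}(v)$, and $2K\leq R$. Its absolute value is at most $\sum_a\E|c_{v,a}|+d_v\max_{f\in\F}\|\log f\|_\infty$. These terms sum to $J(\bar x)$, so \eqref{eq:main} follows from \eqref{eq:value}.
\end{proof}

\begin{rem}\label{rem:sample}
The proof also gives a distributed sampler. Each variable reads its labelled ball of radius $R$ and one shared uniform number $\theta$, and outputs $[\bar x_v]_\theta$. By Lemma~\ref{lem:relax}, the resulting distribution $\nu$ satisfies $\mathrm{KL}(\nu\,\|\,\mu)\leq C|I|/R$.
\end{rem}

The rate $1/R$ cannot be improved, even for the Ising model at bounded degree.

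\begin{thm}\label{thm:lower}
There is a set $\F$ of Boolean log-supermodular functions with the following property. For every $R\geq1$, there are two instances of degree at most $4$ which have the same number $n$ of variables and the same multiset of $R$-balls, but whose values of $\log Z$ differ by at least $n/(2R+2)$.
\end{thm}
\begin{proof}
Let $f(a,a')=e^4$ if $a=a'$, and $f(a,a')=1$ otherwise. Let $\F=\{f,f(\cdot,0),f(\cdot,1)\}$. Take a grid with $m$ rows and $\ell=2R+2$ columns, and apply $f$ to each edge. Form $I_{ij}$ by also applying $f(\cdot,i)$ to each variable in the first column, and $f(\cdot,j)$ to each variable in the last. No $R$-ball meets both of these columns. So the disjoint unions $I_{00}\sqcup I_{11}$ and $I_{01}\sqcup I_{10}$ have the same $R$-balls, and each has $n=2m\ell$ variables. By symmetry, it suffices to show that $Z(I_{01})/Z(I_{00})\leq e^{-m}$ for large $m$.

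Regard the unary constraints as edges to two terminals, on the left and right. Give a set $S$ of edges the weight $(e^4-1)^{|S|}2^{k(S)}$, where $k(S)$ counts the components containing no terminal. Expanding each factor $f$ shows that $Z(I_{00})$ is the total weight, and that $Z(I_{01})$ is the weight of those $S$ which do not connect the terminals. In the normalised measure, each edge is absent with probability at most $2e^{-4}$, conditionally on all other edges. If the terminals are not connected, then a top-to-bottom path in the planar dual crosses only absent edges, and it has length at least $m$. Hence the ratio is at most $(\ell+1)\sum_{k\geq m}(6e^{-4})^k$, which is at most $e^{-m}$ for large $m$.
\end{proof}

Theorem~\ref{thm:main} controls the Gibbs measures themselves, as well as the free energy. Write $|\sigma|=\sum_v\sigma_v$. To \emph{add a field} $h\in\R$ is to replace $\varphi(\sigma)$ by $\varphi(\sigma)+h|\sigma|$.

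\begin{thm}\label{thm:gibbs}
Let $\F$ be as in Theorem~\ref{thm:main}, and let $(I_k)$ be a locally convergent sequence of instances of bounded degree. For all but countably many $h$, the following holds. If $\sigma$ is drawn from the Gibbs measure of $I_k$ with field $h$, and $v$ is a uniform variable, then, for every $R$, the distribution of $B_R(v)$ together with the restriction of $\sigma$ to it converges as $k\to\infty$.
\end{thm}
\begin{proof}
Let $\Phi_k(h)$ be the free energy of $I_k$ with field $h$. These functions are convex and, by Theorem~\ref{thm:main}, they converge to a convex function $\Phi$. Fix any $h$ at which $\Phi$ is differentiable.

Fix a rooted ball $\beta$ of radius $R$ and a configuration $\tau$ of $\beta$. Let $g(\sigma)$ count the isomorphisms $j\colon\beta\to B_R(v)$, over all $v$, with $\sigma\circ j\geq\tau$. By inclusion--exclusion over $\tau$, it suffices to show that $n^{-1}\E_hg$ converges. Since degrees are bounded, there is a constant $M$ such that $g$ and $M|\sigma|-g$ are both nondecreasing in $\sigma$.

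The indicator of $\{\sigma\circ j\geq\tau\}$ is supermodular. So, for $s>0$, adding $sg$ to $\varphi$ gives another locally convergent sequence of log-supermodular instances. Write $\E_{h,s}$ for its Gibbs expectation. By Theorem~\ref{thm:main}, $\Psi_k(s)=n^{-1}\log\E_he^{sg}$ converges. Convexity in $s$, followed by two applications of the FKG inequality~\cite{FKG} using the monotonicity of $M|\sigma|-g$, gives
\[
 \E_hg\ \leq\ \frac{n\Psi_k(s)}s\ \leq\ \E_{h,s}\,g\ \leq\ \E_{h+Ms}\,g\ \leq\ \E_hg+Mn\big(\Phi_k'(h+Ms)-\Phi_k'(h)\big)\,.
\]
The upper limit of $\Phi_k'(h+Ms)-\Phi_k'(h)$, as $k\to\infty$, tends to zero with $s$, because $\Phi$ is differentiable at $h$. So $n^{-1}\E_hg$ converges.
\end{proof}

\section{The dichotomy}\label{sec:dichotomy}

We now let $\F$ be any finite set of positive functions, and allow additional unary weights. Let $\mathcal E$ be the set of functions $\psi\colon D^2\to\R$ obtained by taking a sum of functions $\log f$ $(f\in\F)$ and arbitrary real unary functions, and maximising over auxiliary variables. A sufficiently large unary penalty restricts an auxiliary variable to any chosen nonempty subset of $D$. For ordered pairs $\alpha=(a,a')$ and $\beta=(e,e')$ of distinct elements of $D$, put
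\[
 \psi[\alpha,\beta]=\psi(a,e)+\psi(a',e')-\psi(a,e')-\psi(a',e)\,.
\]
Write $\bar\alpha=(a',a)$, and write $\alpha\sim\beta$ if $\psi[\alpha,\beta]>0$ for some $\psi\in\mathcal E$. The next lemma is essentially due to Kolmogorov and \v Zivn\'y~\cite{KZ}. We include a proof which applies to real values.

\begin{lem}\label{lem:order}
Either $\alpha\sim\bar\alpha$ for some $\alpha$, or some linear order of $D$ makes every $f\in\F$ log-supermodular.
\end{lem}
\begin{proof}
The relation $\sim$ is symmetric, and $\alpha\sim\beta$ implies $\bar\alpha\sim\bar\beta$. It is also transitive. To see this, suppose $\psi_1[\alpha,\beta]>0$ and $\psi_2[\beta,\delta]>0$, and encode the two elements of each pair as $+1$ and $-1$. On these elements, and up to unary terms, $\psi_1$ and $\psi_2$ are $\lambda_1xy$ and $\lambda_2yz$, with $\lambda_1,\lambda_2>0$. Cancel the unary terms in $y$, and maximise over $y=\pm1$. Up to unary terms, the result is $|\lambda_1x+\lambda_2z|$, which shows that $\alpha\sim\delta$.

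Suppose that no $\alpha$ has $\alpha\sim\bar\alpha$. Then the pairs which are related to some pair fall into classes, and each class $S$ is distinct from its reversal $\bar S$. For a class $S$, fix $\beta=(e,e')\in S$. For each $\alpha\in S$, choose $\psi_\alpha\in\mathcal E$ with $\psi_\alpha[\alpha,\beta]>0$, and let
\[
 g_S(x)=\sum_{\alpha\in S}\big(\psi_\alpha(x,e)-\psi_\alpha(x,e')\big)\,.
\]
Then $g_S(a)-g_S(a')=\sum_\alpha\psi_\alpha[(a,a'),\beta]$. A term here can be positive only if $(a,a')\in S$, and negative only if $(a,a')\in\bar S$. So the difference is positive on $S$, negative on $\bar S$, and zero on all other pairs.

Choose one class from each pair $\{S,\bar S\}$, and order $D$ by the sum of the chosen $g_S$, breaking ties arbitrarily. Each class now consists entirely of decreasing pairs or entirely of increasing pairs. Hence $\psi[\alpha,\beta]\geq0$ whenever $\psi\in\mathcal E$ and $\alpha,\beta$ are both decreasing. Fixing all but two arguments of $\log f$ gives a function in $\mathcal E$. So the increments of $\log f$ are nondecreasing in the other coordinates.
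\end{proof}

\begin{thm}[Dichotomy]\label{thm:dichotomy}
Let $\F$ be a finite set of positive functions on $D$.
\begin{enumerate}
\item[(a)] Suppose some linear order of $D$ makes every $f\in\F$ log-supermodular. Then, for every finite set $\U$ of positive unary functions, the instances of $\ncsp(\F\cup\U)$ form a local family.
\item[(b)] Otherwise, there are such a set $\U$ and a degree bound for which it is \NP-hard to estimate $n^{-1}\log Z$ to within $1$. Moreover, within this degree bound, $n^{-1}\log Z$ fails to converge along some locally convergent sequence.
\end{enumerate}
\end{thm}
\begin{proof}
Part~(a) is Theorem~\ref{thm:main}. In case~(b), Lemma~\ref{lem:order} gives $\psi\in\mathcal E$ and $a\neq a'$ with
\[
 \psi(a,a')+\psi(a',a)>\psi(a,a)+\psi(a',a').
\]
Replace $\psi(x,y)$ by $\psi(x,y)+\psi(y,x)+u(x)+u(y)$, for a suitable unary $u$. We obtain a symmetric gadget whose value is some $\delta>0$ on $(a,a')$ and $(a',a)$, is zero on $(a,a)$ and $(a',a')$, and is negative elsewhere. Let $\U$ consist of the exponentials of its unary terms.

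Given a graph $G$ with $m$ edges and no isolated vertices, place the gadget on each edge and repeat every constraint $M$ times. The resulting instance $I(G)$ has $n\leq n_0m$ variables, where $n_0$ does not depend on $G$ or $M$. If $\mathrm{mc}(G)$ is the size of a maximum cut, then
\[
 M\delta\,\mathrm{mc}(G)\ \leq\ \log Z(I(G))\ \leq\ M\delta\,\mathrm{mc}(G)+n\log q\,.
\]
There is an $\eta>0$ such that estimating $\mathrm{mc}(G)$ to within $\eta m$ is \NP-hard on graphs of some bounded degree~\cite{PY,ALMSS}. Taking $M$ large proves the first assertion.

For the second, take non-bipartite $6$-regular Ramanujan graphs $G_k$ with girth tending to infinity~\cite{LPS}. A cut of $G_k$ contains at most a fraction $\frac12+\frac{\sqrt5}6<\frac78$ of its edges, whereas the double cover $G_k\times K_2$ is bipartite. The sequence alternating between $I(G_k)$ and $I(G_k\times K_2)$ converges locally. Its two subsequences have free energies differing by at least $M\delta/(8n_0)-\log q$, which is positive for large $M$.
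\end{proof}

\section{Independent sets and the Potts model}\label{sec:models}

Two central examples are not covered directly by Theorem~\ref{thm:main}. The first has zero weights. For $\lambda>0$, the \emph{hard-core} partition function of a graph is $\sum_S\lambda^{|S|}$, summed over independent sets $S$. The case $\lambda=1$ on bipartite graphs is \bis.

\begin{thm}\label{thm:bis}
For every $\lambda>0$, the hard-core models on bipartite graphs form a local family. The balls need not record the bipartition.
\end{thm}
\begin{proof}
Allow all vertex sets $S$, with a penalty factor $\epsilon$ for each edge inside $S$. Making one such constraint hard reduces the partition function by a factor of at most $1+\lambda\epsilon$. Indeed, deleting a fixed end of that edge maps the sets containing both ends injectively to sets which do not, and multiplies the weight by at least $1/(\lambda\epsilon)$. So the soft and hard versions of $\log Z$ differ by at most $\lambda\epsilon|E|$.

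Apply the soft model to $G\times K_2$, which consists of two copies of $G$. Let the value $1$ mean ``occupied'' on one side, and ``unoccupied'' on the other. The edge function then has $f(1,0)=\epsilon$ and all other values $1$, so it is log-supermodular for $\epsilon\leq1$. The balls of the two copies of a vertex $v$, with their sides, are determined by the ball of $v$ in $G$. The result follows from Theorem~\ref{thm:main}.
\end{proof}

The second example is log-supermodular only in a form with long-range dependence. For real $Q\geq1$, $w>0$ and $h\geq0$, the \emph{random-cluster} partition function of $G=(V,E)$ is
\begin{equation}\label{eq:rc}
 Z=\sum_{S\subseteq E}w^{|S|}\prod_{H}\big(Q-1+e^{h|H|}\big)\,,
\end{equation}
where $H$ runs over the vertex sets of the components of $(V,S)$. For integer $Q$, this is the partition function of the $Q$-colour ferromagnetic Potts model, with weight $1+w$ on monochromatic edges and weight $e^h$ on vertices of one distinguished colour.

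\begin{thm}\label{thm:potts}
For all $Q\geq1$, $w>0$, $h\geq0$ and $\Delta$, the models \eqref{eq:rc} on graphs of maximum degree at most $\Delta$ form a local family.
\end{thm}
\begin{proof}
Changing $h$ by $\delta$ changes $\log Z$ by at most $\delta|V|$, so we may assume $h>0$. Take the $m$ edges as Boolean variables. Then $Z=\sum_Se^{\varphi(S)}$, where
\[
 \varphi(S)=h|V|+|S|\log w+\sum_Hg(|H|),\qquad g(s)=\log\big(1+(Q-1)e^{-hs}\big)\,.
\]
The function $g$ is nonnegative, nonincreasing and convex. The increment on adding an edge is $\log w$ if its ends are already connected. Otherwise, if they lie in components of sizes $s$ and $s'$, it is
\[
 \log w+g(s+s')-g(s)-g(s').
\]
This is at most $\log w$, and is nondecreasing in $s$ and $s'$. So $\varphi$ is supermodular.

Define approximate increments by replacing $g(s)$ with $0$ whenever $s>M$. The error is at most $\eta=3g(M)$, which tends to zero as $M\to\infty$. An approximate increment depends only on the edges within distance $M$ of the edge being added. This is because exploring either end for $M$ steps finds its whole component, or shows that it has more than $M$ vertices. If both components are that large, the value is $\log w$ whether or not they coincide.

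For $x\in[0,1]^E$, order the edges by decreasing $x_e$, breaking ties by time. Let $y(x)$ be the increment vector of the resulting chain, and let $\tilde y(x)$ be its approximation. By Lemma~\ref{lem:lovasz},
\[
 \widehat\varphi(x')\leq\varphi(\varnothing)+\ip{y(x)}{x'}\quad\text{for all }x',\text{ with equality at }x'=x\,.
\]
Use the norm $\|x\|^2=\sum_e\E x_e^2$. Starting from $x^0=0$, put $u^k=\Pi(\tilde y(x^k)+c)$, and obtain $x^{k+1}$ by truncating each coordinate of $x^k+u^k/\sqrt K$ to $[0,1]$. Each $x^k$ is adapted, and $\|u^k\|^2\leq b^2m$ for a constant $b$ depending only on $Q$ and $w$. If $x^*$ maximises $J$, then
\[
 \E\ip{u^k}{x^*-x^k}\geq\log Z-J(x^k)-\eta m.
\]
Therefore
\[
 \|x^{k+1}-x^*\|^2\ \leq\ \|x^k-x^*\|^2-\frac2{\sqrt K}\big(\log Z-J(x^k)-\eta m\big)+\frac{b^2m}K\,.
\]
Summing over $0\leq k<K$, and using $\|x^*\|^2\leq m$, gives
\[
 0\ \leq\ \log Z-\frac1K\sum_{k<K}J(x^k)\ \leq\ \Big(\frac{1+b^2}{2\sqrt K}+\eta\Big)m\,.
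\]
Each $J(x^k)$ is within $\eta m$ of
\[
 |V|\log(Q-1+e^h)+\sum_e\E\big[(\tilde y_e(x^k)+c_e)\,x^k_e\big].
\]
By induction and Observation~\ref{obs:pi}, the term for $e$ depends only on a ball of radius $O(KM)$ about $e$. Share it equally between the ends of $e$, and take $K$ and $M$ large.
\end{proof}

\begin{rem}\label{rem:sparse}
Deleting an edge changes the logarithm of \eqref{eq:rc} by at most $\log(1+w)$. In a locally convergent sequence, deleting all edges at vertices of degree greater than $\Delta$ leaves a locally convergent sequence. By uniform integrability, the number of edges deleted per vertex tends to zero with increasing $\Delta$, uniformly along the sequence. So the random-cluster free energy converges along every locally convergent sequence, without a degree bound.
\end{rem}

\section{The Bethe approximation}\label{sec:bethe}

In this section the weights may be zero. Write $\mathrm H$ for entropy. The \emph{Bethe partition function} of an instance is given by
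\[
 \log\ZB(I)=\max\Big\{\sum_\kappa\big(\E_{\mu_\kappa}\log f_\kappa+\mathrm H(\mu_\kappa)\big)+\sum_v(1-d_v)\,\mathrm H(\mu_v)\Big\}\,.
\]
The maximum is over distributions $\mu_v$ on $D$ and $\mu_\kappa$ on $D^{r_\kappa}$, such that each one-dimensional marginal of $\mu_\kappa$ is the $\mu_v$ of the corresponding variable.

A \emph{$k$-lift} of $I$ has $k$ copies of each variable and constraint. For each occurrence of a variable in a scope, the two sets of copies are joined by a perfect matching. Let $I^{(k)}$ be the lift in which these matchings are uniform and independent. Vontobel~\cite{Von} showed that
\begin{equation}\label{eq:vontobel}
 \log\ZB(I)=\limsup_{k\to\infty}\ \frac1k\log\E\,Z(I^{(k)})\,.
\end{equation}
Indeed, grouping configurations by their empirical distributions gives
\[
 \E\,Z(I^{(k)})=\sum_{(\mu_v),(\mu_\kappa)}\ \prod_v\binom k{k\mu_v}^{1-d_v}\prod_\kappa\bigg[\binom k{k\mu_\kappa}\prod_{\mathbf a}f_\kappa(\mathbf a)^{k\mu_\kappa(\mathbf a)}\bigg]\,,
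\]
with polynomially many terms, and Stirling's formula applies.

Call a ball \emph{acyclic} if its variable--constraint incidence multigraph is a tree. Call a sequence of instances \emph{locally tree-like} if its degrees are uniformly integrable and, for each $R$, the proportion of acyclic $R$-balls tends to $1$.

\begin{thm}\label{thm:bethe}
Along every locally tree-like sequence, $\log Z-\log\ZB=o(n)$ for each of the following models:
\begin{enumerate}
\item[(i)] $\ncsp(\F)$, for any finite set $\F$ of positive log-supermodular functions;
\item[(ii)] the hard-core model on bipartite graphs, for any $\lambda>0$;
\item[(iii)] the ferromagnetic Potts model, for any integer $Q\geq2$, $w>0$ and $h\geq0$.
\end{enumerate}
In case~(i), if all $R$-balls of $I$ are acyclic and $R\geq2$, then $|\log Z-\log\ZB|\leq C|I|/R$.
\end{thm}
\begin{proof}
In case~(iii), we may assume that the degrees are bounded, as in Remark~\ref{rem:sparse}. By \eqref{eq:vontobel}, deleting an edge also changes $\log\ZB$ by at most $\log(1+w)$. Each of the three families is then local and closed under lifts.

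Fix $\epsilon$, and take $R$, $C'$ and $\Lambda$ from Definition~\ref{def:local}. If $B_R(v)$ is acyclic, then every copy of $v$ in every lift has an isomorphic $R$-ball. Let $W$ be the set of all other variables. Every $k$-lift $I'$ therefore satisfies
\[
 \Big|\frac1k\log Z(I')-\log Z(I)\Big|\ \leq\ 2\epsilon|I|+2C'\sum_{v\in W}(1+d_v)\,.
\]
By \eqref{eq:vontobel}, the same bound holds for $|\log\ZB(I)-\log Z(I)|$. The sum over $W$ is $o(n)$, by uniform integrability, and $\epsilon$ is arbitrary.

For the last assertion, let $\Sigma=\sum_v\Lambda_R(B_R(v))$. Theorem~\ref{thm:main} places $k^{-1}\log Z(I')$ in the interval $[\Sigma,\Sigma+C|I|/R]$ for every $k$-lift $I'$, including $I$ itself. So $\log\ZB(I)$ lies there too.
\end{proof}

\begin{rem}
Theorem~\ref{thm:bethe} needs no regularity or uniqueness assumption, and it holds at first-order transitions. It applies, for instance, to the Potts model and to the ferromagnetic Ising model with finitely many field values of mixed sign, on sparse Erd\H os--R\'enyi graphs.
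\end{rem}

\begin{thebibliography}{99}\small
\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM} 45, 1998.
\bibitem{AP} T.~Austin and M.~Podder. Gibbs measures over locally tree-like graphs and percolative entropy over infinite regular trees. \emph{J. Stat. Phys.} 170, 2018.
\bibitem{BBC} F.~Bencs, M.~Borb\'enyi and P.~Csikv\'ari. Random cluster model on regular graphs. \emph{Comm. Math. Phys.} 399, 2023.
\bibitem{BS} I.~Benjamini and O.~Schramm. Recurrence of distributional limits of finite planar graphs. \emph{Electron. J. Probab.} 6, 2001.
\bibitem{BCKL} C.~Borgs, J.~Chayes, J.~Kahn and L.~Lov\'asz. Left and right convergence of graphs with bounded degree. \emph{Random Structures Algorithms} 42, 2013.
\bibitem{Bul} A.~Bulatov. The complexity of the counting constraint satisfaction problem. \emph{J. ACM} 60, 2013.
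\bibitem{BDGJJR} A.~Bulatov, M.~Dyer, L.~A.~Goldberg, M.~Jalsenius, M.~Jerrum and D.~Richerby. The complexity of weighted and unweighted \#CSP. \emph{J. Comput. System Sci.} 78, 2012.
\bibitem{BDGJM} A.~Bulatov, M.~Dyer, L.~A.~Goldberg, M.~Jerrum and C.~McQuillan. The expressibility of functions on the Boolean domain, with applications to counting CSPs. \emph{J. ACM} 60, 2013.
\bibitem{CC} J.-Y.~Cai and X.~Chen. Complexity of counting CSP with complex weights. \emph{J. ACM} 64, 2017.
\bibitem{CDG} X.~Chen, M.~Dyer, L.~A.~Goldberg, M.~Jerrum, P.~Lu, C.~McQuillan and D.~Richerby. The complexity of approximating conservative counting CSPs. \emph{J. Comput. System Sci.} 81, 2015.
\bibitem{DM} A.~Dembo and A.~Montanari. Ising models on locally tree-like graphs. \emph{Ann. Appl. Probab.} 20, 2010.
\bibitem{DMSS} A.~Dembo, A.~Montanari, A.~Sly and N.~Sun. The replica symmetric solution for Potts models on $d$-regular graphs. \emph{Comm. Math. Phys.} 327, 2014.
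\bibitem{DMS} A.~Dembo, A.~Montanari and N.~Sun. Factor models on locally tree-like graphs. \emph{Ann. Probab.} 41, 2013.
\bibitem{DGGJ} M.~Dyer, L.~A.~Goldberg, C.~Greenhill and M.~Jerrum. The relative complexity of approximate counting problems. \emph{Algorithmica} 38, 2004.
\bibitem{DR} M.~Dyer and D.~Richerby. An effective dichotomy for the counting constraint satisfaction problem. \emph{SIAM J. Comput.} 42, 2013.
\bibitem{Elek} G.~Elek. Parameter testing in bounded degree graphs of subexponential growth. \emph{Random Structures Algorithms} 37, 2010.
\bibitem{FKG} C.~Fortuin, P.~Kasteleyn and J.~Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.} 22, 1971.
\bibitem{GJ} L.~A.~Goldberg and M.~Jerrum. Approximating the partition function of the ferromagnetic Potts model. \emph{J. ACM} 59, 2012.
\bibitem{HMJ} T.~Hazan, S.~Maji and T.~Jaakkola. On sampling from the Gibbs distribution with random maximum a-posteriori perturbations. \emph{NIPS}, 2013.
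\bibitem{KZ} V.~Kolmogorov and S.~\v Zivn\'y. The complexity of conservative valued CSPs. \emph{J. ACM} 60, 2013.
\bibitem{Kor} G.~Korpelevich. The extragradient method for finding saddle points and other problems. \emph{Ekonom. i Mat. Metody} 12, 1976.
\bibitem{LY} J.~Liu and Y.~Yin. Approximating \#BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657, 2026.
\bibitem{Lov} L.~Lov\'asz. Submodular functions and convexity. In \emph{Mathematical Programming: The State of the Art}, Springer, 1983.
\bibitem{LPS} A.~Lubotzky, R.~Phillips and P.~Sarnak. Ramanujan graphs. \emph{Combinatorica} 8, 1988.
\bibitem{Nar} I.~Narang. The C-3PO framework: algorithms for \#BIS-hard problems on graphs with low threshold rank or high girth. arXiv:2610.42011, 2026.
\bibitem{Nem} A.~Nemirovski. Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems. \emph{SIAM J. Optim.} 15, 2004.
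\bibitem{PY} C.~Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. System Sci.} 43, 1991.
\bibitem{Ruo} N.~Ruozzi. The Bethe partition function of log-supermodular graphical models. \emph{NIPS}, 2012.
\bibitem{Rust} J.~Rust. Optimal replacement of GMC bus engines: an empirical model of Harold Zurcher. \emph{Econometrica} 55, 1987.
\bibitem{SS} A.~Sly and N.~Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.} 42, 2014.
\bibitem{Top} D.~Topkis. Minimizing a submodular function on a lattice. \emph{Oper. Res.} 26, 1978.
\bibitem{Von} P.~Vontobel. Counting in graph covers: a combinatorial characterization of the Bethe entropy function. \emph{IEEE Trans. Inform. Theory} 59, 2013.
\bibitem{Yos} Y.~Yoshida. Optimal constant-time approximation algorithms and (unconditional) inapproximability results for every bounded-degree CSP. \emph{STOC}, 2011.
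\end{thebibliography}

\end{document}
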